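\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts}
\title{Kicked Shears and the Ergodicity of the Triangle Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\spadesuit$ \newline}

\def\C{\mathbf{C}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\T{\mathbf{T}}
\def\Z{\mathbf{Z}}

\begin{document}
\maketitle

\begin{abstract}
In this paper we settle the ergodicity problem for the triangle map of
Casati and Prosen, a piecewise affine map of the torus with two
parameters. The map is ergodic unless both parameters are rational, and
it is weakly mixing exactly when the size of its jump is irrational.
The result has a parallel in Schwartz's work on square turning maps:
the compactification of an infinite piecewise translation may shear
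along its leaves, and the shear destroys periodic points. We show that
such a shear also destroys every eigenfunction which varies along the
leaves. The same theorem shows that, in any dimension, almost every
translate of a polytope exchange of the torus is ergodic. We do not
decide whether the triangle map is strongly mixing.
\end{abstract}

\section{Introduction}

\subsection{Background}

A {\it piecewise affine map\/} of a torus cuts the torus into finitely
many polytopes and applies an affine map to each one. We consider maps
which are bijective off a null set, and for which all the affine maps
have the same linear part. If this linear part is the identity, the map
is a {\it polytope exchange transformation\/}, or PET. If it is a
nontrivial shear, we call the map {\it parabolic\/}. Under a parabolic
map, nearby orbits drift apart at a linear rate until a discontinuity
separates them.

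The ergodic theory of these maps is well developed in two cases. The
continuous parabolic maps are treated in [{\bf F\/}]. For interval
exchanges and their suspensions, renormalization gives ergodicity and
weak mixing for typical parameters. See [{\bf KMS\/}], [{\bf AF\/}], and
[{\bf ACF\/}]. There is no general renormalization theory for PETs in
higher dimensions, or for discontinuous parabolic maps, and much of what
is believed about them rests on experiment.

In [{\bf S\/}], Schwartz studied infinite rectangle exchanges built from
two incommensurable square grids. He realized these systems, for all
offsets of the grids at once, on the leaves of a linear foliation of a
single torus. For the systems he calls {\it drifters\/}, the map of the
torus is parabolic and shears along the leaves. A periodic disk in one
leaf then cannot continue to the neighboring leaves, and so only
countably many leaves carry periodic points [{\bf S\/}, \S 3.4].

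Our goal is to prove an analogous statement for
measurable sets, and to apply it to a system which [{\bf S\/}] does not
consider.

\subsection{A Motivating Example}

Let $\T=\R/\Z$ and $e(t)=e^{2\pi i t}$. Let $\theta:\T\to\{\pm1\}$ equal
$1$ on $[0,1/2)$ and $-1$ on $[1/2,1)$. Given an irrational $\alpha$ and
an offset $c$, we have an infinite interval exchange on $\T\times\Z$:
\begin{equation}
\label{infinite}
F_c(x,n)=(x+c+n'\alpha,\ n'), \hskip 30pt n'=n+\theta(x).
\end{equation}
We call $n$ the {\it level\/}. The map $(x,n)\mapsto(x,c+n\alpha)$ embeds
$\T\times\Z$ in $\T^2$ as a dense union of horizontal circles. It turns
all the maps $F_c$ into a single parabolic map of $\T^2$, namely the case
$\beta=0$ of
\begin{equation}
\label{triangle}
T_{\alpha,\beta}(x,y)=(x+y',\ y'), \hskip 30pt y'=y+\alpha\theta(x)+\beta.
\end{equation}

This is the {\it triangle map\/}. Casati and Prosen [{\bf CP\/}] derived
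it from billiards in a long thin triangle. (They use circles of length
$2$, which only rescales the parameters.) They gave numerical evidence
that it is ergodic and mixing for typical irrational parameters. The case
$\beta=0$, in which orbits spread very slowly, appears in [{\bf KH\/}].
The map has since become a standard model of irregular motion without
exponential instability. See [{\bf DOW\/}] for its quantization,
[{\bf NRV\/}] for its action on rational points, and [{\bf HDIPB\/}] for
an extensive numerical and heuristic study of its ergodic properties.

Two cases are classical. When $\alpha=0$ the map is a skew translation.
When $\alpha$ and $\beta$ are both rational, it is a one-parameter family
of finite interval exchanges. As far as we know, it has remained open
whether the triangle map is ergodic for almost all parameters.

Schwartz's argument applies at once to the periodic points. On a polygon
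where $T_{\alpha,\beta}^n$ is affine, raising a point by $t$ adds $nt$ to
its horizontal displacement. So the points of period $n$ lie on finitely
many horizontal circles. The problem is to make the same shear act on an
invariant set about which we know nothing but measurability.

\subsection{Dynamical Results}

All our statements refer to Haar measure. Recall that a map of a
probability space is {\it weakly mixing\/} if its only eigenfunctions in
$L^2$ are the constants. Here is our main result.

\begin{theorem}
\label{main}
The triangle map $T_{\alpha,\beta}$ is ergodic if and only if at least
one of $\alpha$ and $\beta$ is irrational. It is weakly mixing if and
only if $\alpha$ is irrational. For all parameters, every eigenfunction
lies in the closed span of the functions $e(ky)$ with $k\in\Z$ and
$2k\alpha\in\Z$.
\end{theorem}

There is no Diophantine condition and no exceptional set of parameters.
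Theorem \ref{main} settles the ergodicity part of the Casati--Prosen
problem. It falls short of their other prediction: we prove weak mixing,
and strong mixing remains open.

Going back to the noncompact system, we get

\begin{corollary}
\label{levels}
Let $\alpha$ be irrational. For almost every $c$, almost every orbit of
$F_c$ returns to its initial level infinitely often, and spends a zero
fraction of its time in any finite set of levels.
\end{corollary}

The dimension and the shape of the jump play no role. Say that a
{\it step function\/} on $\T^d$ is a function which is constant on each
cell of a finite partition into polytopes with nonempty interior.

\begin{theorem}
\label{general}
Let $S$ be a PET of $\T^d$ and let $\kappa:\T^d\to\T^d$ be a step
function. The map
$$(x,y)\mapsto(S(x)+y',\ y'), \hskip 30pt y'=y+\kappa(x)$$
is ergodic if and only if the values of $\kappa$ generate a dense
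subgroup of $\T^d$. It is weakly mixing if and only if the differences of
these values generate a dense subgroup.
\end{theorem}

We can even take infinitely many interacting particles.

\begin{theorem}
\label{chain}
Let $\gamma$ be irrational. The map of $\T^{\Z}\times\T^{\Z}$ given by
$$y_j'=y_j+\gamma\theta(x_{j+1}-x_j)-\gamma\theta(x_j-x_{j-1}),
\hskip 30pt x_j'=x_j+y_j'$$
is weakly mixing.
\end{theorem}

Our next result concerns the PETs themselves. For $d=1$ its first
statement follows from [{\bf KMS\/}], and its second is close to results
in [{\bf AF\/}] and [{\bf ACF\/}].

\begin{theorem}
\label{pet}
Let $S$ be any PET of $\T^d$. For almost every $y\in\T^d$, the PET
$S_y(x)=S(x)+y$ is ergodic. Moreover $S_y$ is weakly mixing for almost
every $y$, unless there is a nonzero $m\in\Z^d$ for which
$e(m\cdot(S(x)-x))$ is constant.
\end{theorem}

Finally, here is a result about several incommensurable grids on the
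line, each of which exerts a force on a particle.

\begin{theorem}
\label{grids}
Let $f_1,...,f_n$ be nonconstant real step functions on $\R$ with periods
$s_1,...,s_n$, where $1/s_1,...,1/s_n$ are linearly independent over
$\Q$. For almost every $(c_1,...,c_n)$, the velocity $y$ is unbounded
along almost every forward orbit of the planar map
$$y'=y+\sum_{j=1}^n f_j(x-c_j), \hsk 30pt x'=x+y'.$$
\end{theorem}

\subsection{The Shear Theorem}

All these results come from one statement. Let $X$ be a compact
metrizable abelian group. Let $Y$ be another such group, or else $\R^d$.
The reader may prefer to think of $X=Y=\T$. We are given
\begin{itemize}
\item a continuous homomorphism $\Psi:Y\to X$,
\item an invertible measure preserving map $S:X\to X$,
\item a measurable map $\kappa:X\to Y$.
\end{itemize}
We define the {\it kick\/} $K$ and the {\it shear\/} $L$ on $X\times Y$ by
\begin{equation}
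K(x,y)=(S(x),\ y+\kappa(x)), \hskip 30pt L(x,y)=(x+\Psi(y),\ y).
\end{equation}
Both are invertible and preserve measure. We call $T=L\circ K$ a
{\it kicked shear\/}.

A {\it direction\/} is a continuous homomorphism $v:\R\to Y$. We set
$h=\Psi\circ v$. The direction is {\it tame\/} if there are sets
$B_\epsilon\subset X$, of measure $O(\epsilon)$ as $\epsilon\to0$, such
that
\begin{equation}
\label{tame}
S(x+h(t))=S(x)+h(t), \hskip 30pt \kappa(x+h(t))=\kappa(x)
\end{equation}
whenever $x\notin B_\epsilon$ and $|t|\leq\epsilon$. If $X$ is a torus,
$S$ is a PET, and $\kappa$ is a step function, then every direction is
tame. We just let $B_\epsilon$ be a neighborhood of the walls of the
partitions, of width proportional to $\epsilon$.

\begin{theorem}[Shear]
\label{shear}
Let $T$ be a kicked shear. Let $f:X\times Y\to\C$ be bounded, measurable,
and zero outside a compact set. Suppose that $f\circ T=\lambda f$ almost
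everywhere, where $|\lambda|=1$. Then for every tame direction and every
$t\in\R$,
$$f(x+h(t),y)=f(x,y) \hskip 20pt \text{almost everywhere.}$$
\end{theorem}

Here is an informal description of the proof. Each Fourier mode has a
horizontal frequency $\xi$ and a vertical frequency $\eta$. We think of
$\xi$ as momentum, and we add up the momentum of the modes with $\eta$
below some fixed value.

\begin{itemize}
\item The kick preserves $\eta$. Away from its discontinuities it
commutes with small horizontal translations. So, apart from the
discontinuities, it does not change the total.

\item The shear moves a mode up or down according to the sign of $\xi$.
Every mode which crosses the fixed value changes the total with the same
sign.

\item For an eigenfunction the total cannot change. So nothing crosses,
and only the modes with $\xi=0$ are present.
\end{itemize}

The total momentum of a measurable function need not be defined, and the
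discontinuities cannot be ignored. We deal with both problems by fading
the eigenfunction out along long orbit segments which pass near a
discontinuity.

A shear along the leaves of a compactification also appears in
[{\bf S\/}]. The bookkeeping above is a positive commutator argument,
and that method is borrowed. It is standard in spectral theory
[{\bf M\/}], and it has been applied to smooth parabolic systems
[{\bf T\/}]. Our commutator is closely related to the one used in
[{\bf JLT\/}] to prove the velocity averaging lemmas of kinetic theory
[{\bf GLPS\/}]. Its counterpart for geodesic flows is the energy identity
of [{\bf GK\/}], which has been developed for flat cone surfaces in
[{\bf FM\/}]. Identities of that type are natural for polygonal billiards
as well, and we claim neither results nor priority in that setting.

\subsection{Organization}

\begin{itemize}
\item In \S 2 we prove the Shear Theorem. The proof uses only
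Plancherel's theorem and the invariance of the measure.

\item In \S 3 we prove Theorem \ref{main}, Corollary \ref{levels}, and
Theorems \ref{general} and \ref{chain}.

\item In \S 4 we prove Theorems \ref{pet} and \ref{grids}. We then apply
the Shear Theorem to the square turning maps, and say what remains open.
\end{itemize}

\section{The Shear Theorem}

\subsection{The Main Construction}

We fix a tame direction $v$ and a real number $a$. All norms are norms in
$L^2$, and inner products are linear in the first variable.

A character of $X\times Y$ is a pair $(m,k)$, where $m$ is a character of
$X$ and $k$ is a character of $Y$. We write the Fourier transform as
$\widehat u(m,k)$. An integral with no stated domain is taken over the
dual group, normalized so that Plancherel's theorem holds. For the
triangle map it is a sum over $\Z^2$. We define real numbers
$\xi=\xi(m)$ and $\eta=\eta(k)$ by
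\begin{equation}
m(h(t))=e^{i\xi t}, \hskip 30pt k(v(t))=e^{i\eta t}.
\end{equation}

We use the following unitary operators on $L^2(X\times Y)$:
\begin{equation}
U_Ku=u\circ K^{-1}, \hskip 15pt
U_Lu=u\circ L^{-1}, \hskip 15pt
U=U_LU_K,
\end{equation}
\begin{equation}
H_tu(x,y)=u(x-h(t),y).
\end{equation}
Thus $Uu=u\circ T^{-1}$, and $H_t$ multiplies $\widehat u$ by
$e^{-i\xi t}$. As a bounded substitute for the horizontal derivative, we
take
\begin{equation}
\label{defA}
A_\epsilon=\frac{1}{i\epsilon^2}\int_0^\epsilon(H_{-t}-H_t)\,dt.
\end{equation}

\begin{lemma}
\label{symbol}
$A_\epsilon$ multiplies $\widehat u$ by a real function
$q_\epsilon(\xi)$, which satisfies
$$\xi\, q_\epsilon(\xi)\geq0, \hskip 20pt
|q_\epsilon(\xi)|\leq\min(|\xi|,2/\epsilon), \hskip 20pt
\lim_{\epsilon\to0}q_\epsilon(\xi)=\xi.$$
For each $u\in L^2$ we have $\epsilon\|A_\epsilon u\|\to0$ as
$\epsilon\to0$.
\end{lemma}

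\startproof
We compute that $q_\epsilon(0)=0$ and, for $\xi\neq0$,
$$q_\epsilon(\xi)=\frac{2}{\epsilon^2}\int_0^\epsilon\sin(\xi t)\,dt
=\frac{2(1-\cos\epsilon\xi)}{\epsilon^2\xi}.$$
The limit is clear, and the inequalities come from
$0\leq1-\cos s\leq\min(s^2/2,|s|)$. The functions $\epsilon q_\epsilon$
are bounded by $2$ and tend to $0$ pointwise. So the last statement
follows from dominated convergence.
\endproof

Let $\Pi$ be the orthogonal projection which multiplies $\widehat u$ by
$1_{\{\eta<a\}}$. We define the {\it momentum form\/}
\begin{equation}
Q_\epsilon(u,w)=\langle\Pi u,A_\epsilon w\rangle
=\int q_\epsilon(\xi)\,1_{\{\eta<a\}}\,\widehat u\,\overline{\widehat w}.
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}
\label{CS}
|Q_\epsilon(u,w)|\leq\min\big(\|A_\epsilon u\|\,\|w\|,\ \|u\|\,\|A_\epsilon w\|\big).
\end{equation}

Let $W_a$ be the set of characters for which exactly one of the two
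numbers $\eta$ and $\eta+\xi$ is less than $a$. We define the
{\it flux form\/}
\begin{equation}
J_\epsilon(u,w)=\int_{W_a}|q_\epsilon(\xi)|\,\widehat u\,\overline{\widehat w}.
\end{equation}
Note that $J_\epsilon(u,u)\geq0$.

\subsection{The Kick and the Shear}

We say that $w\in L^2$ is {\it clear\/} if it vanishes almost everywhere
on $B_\epsilon\times Y$.

\begin{lemma}
\label{kick}
If $w$ is clear, then $Q_\epsilon(U_Ku,U_Kw)=Q_\epsilon(u,w)$ for all
$u\in L^2$.
\end{lemma}

\startproof
The map $K$ commutes with every translation of the $Y$ factor. Hence
$U_K$ commutes with every bounded Fourier multiplier which depends only
on $k$. In particular $\Pi U_Ku=U_K\Pi u$.

Let $|t|\leq\epsilon$ and let $\sigma_t(x,y)=(x+h(t),y)$. By Equation
\ref{tame}, the invertible measure preserving maps $K\circ\sigma_t$ and
$\sigma_t\circ K$ agree outside $B_\epsilon\times Y$. So they agree almost
everywhere on the set $\{w\neq0\}$, and they push $w$ forward to the same
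function. That is, $U_KH_tw=H_tU_Kw$. Equation \ref{defA} now gives
$A_\epsilon U_Kw=U_KA_\epsilon w$. Since $U_K$ is unitary,
$$\langle\Pi U_Ku,A_\epsilon U_Kw\rangle
=\langle U_K\Pi u,U_KA_\epsilon w\rangle
=\langle\Pi u,A_\epsilon w\rangle.$$
This is the desired equation.
\endproof

\begin{lemma}
\label{twist}
For all $u,w\in L^2$,
$$Q_\epsilon(u,w)-Q_\epsilon(U_L^{-1}u,U_L^{-1}w)=J_\epsilon(u,w).$$
\end{lemma}

\startproof
We have $U_L^{-1}u(x,y)=u(x+\Psi(y),y)$. After a change of variables in
$x$, we see that the Fourier transform of this function at
$(m,\ k\cdot(m\circ\Psi))$ equals $\widehat u(m,k)$. The character
$k\cdot(m\circ\Psi)$ has vertical frequency $\eta+\xi$. Therefore the
left hand side of our equation is
$$\int q_\epsilon(\xi)\big(1_{\{\eta<a\}}-1_{\{\eta+\xi<a\}}\big)\,
\widehat u\,\overline{\widehat w}.$$
The difference of indicator functions vanishes off $W_a$. On $W_a$ it
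equals the sign of $\xi$. By Lemma \ref{symbol}, its product with
$q_\epsilon(\xi)$ is $|q_\epsilon(\xi)|\,1_{W_a}$.
\endproof

\begin{corollary}
\label{balance}
If $w$ is clear, then for all $u\in L^2$,
$$Q_\epsilon(Uu,Uw)-Q_\epsilon(u,w)=J_\epsilon(Uu,Uw).$$
\end{corollary}

\startproof
Apply Lemma \ref{twist} to $Uu$ and $Uw$. Since $U_L^{-1}U=U_K$, Lemma
\ref{kick} identifies the second term with $Q_\epsilon(u,w)$.
\endproof

We emphasize that only one of the two functions has to be clear. The
other one can be the eigenfunction itself.

\subsection{The Cutoff}

Now let $f$ be as in the Shear Theorem. The finite measure
$d\nu=|f|^2\,dx\,dy$ is $T$-invariant. Since $f$ is bounded and vanishes
outside a compact set, there is a constant $C$ such that
\begin{equation}
\label{small}
\nu(B_\epsilon\times Y)\leq C^2\epsilon/4
\end{equation}
for all small $\epsilon$. We define
\begin{equation}
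\omega=\epsilon\|A_\epsilon f\|, \hskip 25pt
N=\lfloor\omega/\epsilon\rfloor+1, \hskip 25pt
\delta=\sqrt{N\epsilon}.
\end{equation}
These numbers depend on $\epsilon$. By construction,
\begin{equation}
\label{omega}
\omega\leq\delta^2\leq\omega+\epsilon.
\end{equation}
Lemma \ref{symbol} says that $\omega\to0$ as $\epsilon\to0$. Hence
$\delta\to0$ as well.

For $z\in X\times Y$, let $\tau(z)$ be the least value of $|n|$, over
$n\in\Z$, such that $T^n(z)\in B_\epsilon\times Y$. We set
$\tau(z)=\infty$ if there is no such $n$. Define
\begin{equation}
\chi=\min(1,\tau/N), \hskip 25pt
w=\chi f, \hskip 25pt
w'=(\chi\circ T^{-1})f.
\end{equation}
The function $w$ is clear, because $\tau=0$ on $B_\epsilon\times Y$. Also
\begin{equation}
\label{eigen}
Uf=\overline\lambda f, \hskip 30pt Uw=\overline\lambda w'.
\end{equation}

\begin{lemma}
\label{cutoff}
We have $\|w-f\|\leq C\delta$ and $\|w'-f\|\leq C\delta$ and
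$\|w'-w\|\leq C\epsilon/\delta$.
\end{lemma}

\startproof
Let $E=\{\chi<1\}$. This set is the union of the sets
$T^n(B_\epsilon\times Y)$ with $|n|<N$. Since $\nu$ is invariant,
Equation \ref{small} gives
$$\nu(E\cup T(E))\leq4N\,\nu(B_\epsilon\times Y)\leq C^2\delta^2.$$
Off $E\cup T(E)$, both $\chi$ and $\chi\circ T^{-1}$ equal $1$. They take
values in $[0,1]$ everywhere. This gives the first two bounds.

One step of $T$ changes $\tau$ by at most $1$. Hence
$|\chi\circ T^{-1}-\chi|\leq1/N$ everywhere, and
$$\|w'-w\|\leq C\delta/N=C\epsilon/\delta.$$
This is the third bound.
\endproof

\noindent
{\bf Remark:\/}
We have not assumed anything about how quickly orbits return to the
discontinuities. Quick returns only make $E$ smaller. This is why no
Diophantine condition appears.

\subsection{Two Estimates}

We apply Corollary \ref{balance} twice, first with $u=f$ and then with
$u=w$. The factors $\overline\lambda$ in Equation \ref{eigen} cancel out
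of both forms.

\begin{lemma}
\label{mixed}
$|J_\epsilon(f,w')|\leq C\delta$.
\end{lemma}

\startproof
Taking $u=f$, we get
$$J_\epsilon(f,w')=Q_\epsilon(f,w')-Q_\epsilon(f,w)=Q_\epsilon(f,w'-w).$$
By Equation \ref{CS}, Lemma \ref{cutoff}, and Equation \ref{omega},
$$|J_\epsilon(f,w')|\leq\|A_\epsilon f\|\,\|w'-w\|
\leq\frac{\omega}{\epsilon}\cdot\frac{C\epsilon}{\delta}\leq C\delta.$$
This completes the proof.
\endproof

\begin{lemma}
\label{pure}
$J_\epsilon(w',w')\leq2C(\delta+2C)$.
\end{lemma}

\startproof
Taking $u=w$, we get
$$J_\epsilon(w',w')=Q_\epsilon(w',w')-Q_\epsilon(w,w)
=Q_\epsilon(w'-w,w')+Q_\epsilon(w,w'-w).$$
The operator $A_\epsilon$ has norm at most $2/\epsilon$. So, by Lemma
\ref{cutoff},
$$\|A_\epsilon w\|\leq\|A_\epsilon f\|+\frac2\epsilon\|w-f\|
\leq\frac{\delta^2+2C\delta}{\epsilon}.$$
The same bound holds for $w'$. Equation \ref{CS} now gives
$$J_\epsilon(w',w')\leq\|w'-w\|\big(\|A_\epsilon w'\|+\|A_\epsilon w\|\big)
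\leq\frac{C\epsilon}{\delta}\cdot\frac{2(\delta^2+2C\delta)}{\epsilon}.$$
This is the stated bound.
\endproof

\subsection{The End of the Proof}

Lemma \ref{mixed} says that a certain flux tends to $0$. Lemma
\ref{pure} supplies the compactness needed to identify its limit.

\begin{lemma}
\label{vanish}
$\widehat f=0$ almost everywhere on $W_a$.
\end{lemma}

\startproof
Consider the following functions on $W_a$:
$$g=|\xi|^{1/2}\,\widehat f, \hskip 25pt
g_\epsilon=|q_\epsilon(\xi)|^{1/2}\,\widehat f, \hskip 25pt
g_\epsilon'=|q_\epsilon(\xi)|^{1/2}\,\widehat{w'}.$$
Fix $R>0$, and restrict to the part of $W_a$ where $|\xi|\leq R$. There
$g_\epsilon\to g$ in $L^2$, by Lemma \ref{symbol} and dominated
convergence. There we also have
$\|g_\epsilon'-g_\epsilon\|\leq\sqrt R\,C\delta$, by Lemma \ref{cutoff}.
Hence $g_\epsilon'\to g$ in $L^2(W_a\cap\{|\xi|\leq R\})$ for every $R$.

By Lemma \ref{pure}, the functions $g_\epsilon'$ are bounded in
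$L^2(W_a)$ as $\epsilon\to0$. It follows that $g\in L^2(W_a)$, and that
$g_\epsilon'\to g$ weakly in $L^2(W_a)$.

Now that we know $g\in L^2(W_a)$, we can use $|g_\epsilon|\leq|g|$ and
dominated convergence to see that $g_\epsilon\to g$ strongly in
$L^2(W_a)$. Pairing the strongly convergent family with the weakly
convergent one, we get
$$\|g\|^2=\lim_{\epsilon\to0}\langle g_\epsilon,g_\epsilon'\rangle
=\lim_{\epsilon\to0}J_\epsilon(f,w')=0.$$
The last equality is Lemma \ref{mixed}. Since $\xi\neq0$ on $W_a$, the
lemma follows.
\endproof

The number $a$ was arbitrary. If $\xi\neq0$ then some rational $a$ lies
strictly between $\eta$ and $\eta+\xi$. So the set $\{\xi\neq0\}$ is the
union of countably many sets $W_a$, and $\widehat f$ vanishes almost
everywhere on it. Since $H_t$ multiplies $\widehat f$ by $e^{-i\xi t}$,
we have $H_tf=f$ for all $t$. This completes the proof of the Shear
Theorem.

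\section{The Triangle Map and its Relatives}

\subsection{The Eigenfunctions}

Say that a kicked shear is {\it full\/} if the sets $h(\R)$, taken over
all tame directions, generate a dense subgroup of $X$.

\begin{lemma}
\label{full}
If $T$ is full, then any $f$ as in the Shear Theorem agrees almost
everywhere with a function of $y$ alone.
\end{lemma}

\startproof
Translations act continuously on $L^2$. So the translations of $X$ which
fix $f$ form a closed subgroup. By the Shear Theorem this subgroup is
dense, and hence it is all of $X$. Now average $f$ over $X$.
\endproof

\begin{lemma}
\label{characters}
Suppose that $T$ is full and $Y$ is compact. The space of $f\in L^2$ with
$f\circ T=\lambda f$ is the closed span of the characters $k$ of $Y$ such
that $k(\kappa(x))=\lambda$ for almost every $x$.
\end{lemma}

\startproof
Each such character is an eigenfunction with eigenvalue $\lambda$.
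Conversely, let $f\neq0$ be an eigenfunction. Then $|\lambda|=1$, and
$|f|$ is invariant. The bounded functions $f\cdot1_{\{|f|\leq R\}}$
satisfy the same equation and converge to $f$ in $L^2$. By Lemma
\ref{full} they depend only on $y$. Hence so does $f$.

For almost every $x$, we now have $f(y+\kappa(x))=\lambda f(y)$ for
almost every $y$. Taking Fourier coefficients in $y$, we get
$k(\kappa(x))\widehat f(k)=\lambda\widehat f(k)$. So only the stated
characters can occur in $f$.
\endproof

\subsection{Proof of Theorems \ref{main} and \ref{general}}

For Theorem \ref{general}, we take $X=Y=\T^d$ and let $\Psi$ be the
identity. Every direction is tame, so $T$ is full. Lemma
\ref{characters} says that $T$ has a nonconstant invariant function
exactly when some nontrivial character equals $1$ on all the values of
$\kappa$. Likewise, $T$ has a nonconstant eigenfunction exactly when some
nontrivial character equals $1$ on all the differences of these values.
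A subgroup of $\T^d$ is dense if and only if no nontrivial character is
identically $1$ on it. This proves Theorem \ref{general}.

The triangle map is the case where $d=1$, the map $S$ is the identity,
and $\kappa$ takes the values $\beta\pm\alpha$. The character $e(ky)$ is
an eigenfunction exactly when
$$e(k(\beta+\alpha))=e(k(\beta-\alpha)),$$
that is, when $2k\alpha\in\Z$. This happens for some $k\neq0$ if and only
if $\alpha$ is rational. The character is invariant when, in addition,
$k(\beta+\alpha)\in\Z$. Both conditions hold for some $k\neq0$ if and
only if $\alpha$ and $\beta$ are rational. In view of Lemma
\ref{characters}, this proves Theorem \ref{main}.

\subsection{Proof of Corollary \ref{levels}}

We use the following theorem of Atkinson [{\bf A\/}]. For an ergodic
automorphism of a probability space, the Birkhoff sums of an integrable,
integer-valued function of mean zero vanish infinitely often, almost
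surely.

By Theorem \ref{main}, the map $T_{\alpha,0}$ is ergodic, and $\theta(x)$
has mean zero. So almost every point of $\T^2$ has two properties: its
orbit is equidistributed, and the Birkhoff sums of $\theta$ along its
orbit vanish infinitely often. For each $n$, the map
$(x,c)\mapsto(x,c+n\alpha)$ preserves measure. Hence, for almost every
$(x,c)$, all the points $(x,c+n\alpha)$ have both properties.

The orbit of $(x,c+n\alpha)$ is the image of the $F_c$-orbit of $(x,n)$,
and the change in level is the Birkhoff sum of $\theta$. This gives the
first statement. A finite set of levels maps onto a finite union of
circles. This is a closed null set, so an equidistributed orbit spends a
zero fraction of its time there. This gives the second statement.

\subsection{Proof of Theorem \ref{chain}}

We take $X=Y=\T^{\Z}$, and let $\Psi$ and $S$ be the identity. We set
$$\theta_j=\theta(x_{j+1}-x_j), \hskip 30pt
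\kappa_j(x)=\gamma(\theta_j-\theta_{j-1}).$$
Moving the single coordinate $x_j$ by at most $\epsilon$ can change
$\kappa$ only if $x_{j+1}-x_j$ or $x_j-x_{j-1}$ lies within $\epsilon$ of
$\{0,1/2\}$. This event has measure at most $8\epsilon$. So every
coordinate direction is tame, and $T$ is full.

A character of $Y$ has the form $e(\sum k_jy_j)$, where the integers
$k_j$ are zero for all but finitely many $j$. Its value at $\kappa(x)$ is
$$e\Big(\gamma\sum_j(k_j-k_{j+1})\theta_j\Big).$$
The $\theta_j$ are independent fair signs. So this expression is almost
everywhere constant only if $2\gamma(k_j-k_{j+1})\in\Z$ for all $j$.
Since $\gamma$ is irrational, all the $k_j$ must be equal, and hence
zero. Lemma \ref{characters} finishes the proof.

\section{Polytope Exchanges and Grids}

\subsection{Proof of Theorem \ref{pet}}

We gather the maps $S_y\times S_y$ into one kicked shear, in which the
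parameter $y$ is a coordinate. Take $X=\T^d\times\T^d$ and $Y=\T^d$ and
$\Psi(y)=(y,y)$. Take $\kappa=0$, and let the map of $X$ be the PET
$S\times S$. Every direction is tame.

Let $D\subset L^2(X)$ be the closed subspace of functions which are
invariant under all the diagonal translations.

\begin{lemma}
\label{diagonal}
For almost every $y$, every invariant $L^2$ function of $S_y\times S_y$
belongs to $D$.
\end{lemma}

\startproof
Let $G$ be a character of $X$, considered as a function on $X\times Y$.
Let $G^*$ be the almost everywhere limit of its Birkhoff averages under
$T$. This is a bounded invariant function. By the Shear Theorem, it is
invariant under the diagonal translations of $X$. Hence
$G^*(\cdot,y)\in D$ for almost every $y$.

For almost every $y$, the function $G^*(\cdot,y)$ is also the orthogonal
projection of $G$ onto the invariant functions of $S_y\times S_y$. There
are countably many characters, and they span $L^2(X)$. So, for almost
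every $y$, the whole range of this projection lies in $D$.
\endproof

Let $y$ be as in Lemma \ref{diagonal}, and let $u$ be an eigenfunction of
$S_y$. The function $u(x)\overline{u(x')}$ is invariant under
$S_y\times S_y$, so it belongs to $D$. In terms of Fourier coefficients,
$$\widehat u(m)\,\overline{\widehat u(m')}=0 \hskip 20pt
\text{whenever } m\neq m'.$$
Hence $u$ is a multiple of a single character $e(m\cdot x)$.

This character is an eigenfunction exactly when $e(m\cdot(S(x)-x))$ is
equal to some constant $b_m$. That proves the statement about weak
mixing. The eigenvalue is then $b_m\,e(m\cdot y)$. When $m\neq0$, the
eigenvalue equals $1$ only for a null set of $y$. Removing these
countably many null sets, we get the statement about ergodicity.

\subsection{Proof of Theorem \ref{grids}}

Following [{\bf S\/}], we compactify by giving each grid its own torus
factor. Take $X=\T^n$ and $Y=\R$, let $S$ be the identity, and set
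\begin{equation}
\Psi(y)=\bigg(\frac{y}{s_1},...,\frac{y}{s_n}\bigg), \hskip 30pt
\kappa(x_1,...,x_n)=\sum_{j=1}^nf_j(s_jx_j).
\end{equation}
By our hypothesis on the periods, $\Psi$ has dense image. So the kicked
shear $T$ is full. The map
\begin{equation}
\label{embed}
(x,y)\mapsto\bigg(\frac{x-c_1}{s_1},...,\frac{x-c_n}{s_n},\ y\bigg)
\end{equation}
intertwines the planar system with $T$.

Fix $R$. Let $E\subset X\times\R$ be the set of points whose entire
forward orbit, starting from time $0$, lies in $X\times[-R,R]$. This set
has finite measure, and $T(E)\subset E$. Hence $E$ is invariant up to a
null set. By Lemma \ref{full}, $E$ agrees up to a null set with
$X\times E_0$, for some $E_0\subset[-R,R]$.

Since $\kappa$ is not constant, it takes some value $b\neq0$ on a set of
positive measure. The invariance of $E$ forces $E_0+b=E_0$, up to a null
set. But $E_0$ is bounded. Hence $E_0$ is null.

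Letting $R\to\infty$, we see that $y$ is unbounded along almost every
forward orbit of $T$. Equation \ref{embed}, considered as a map of all
the variables $(c_1,...,c_n,x,y)$, pulls null sets back to null sets.
Theorem \ref{grids} now follows from Fubini's theorem.

\subsection{Square Turning Maps}

Here we return to the systems in [{\bf S\/}]. Let $s$ be irrational.
Consider two square grids in $\C$, of side lengths $1$ and $s$. Each grid
defines a map which gives every one of its squares a quarter turn. Let
$g$ be a word in these two maps whose total exponent is divisible by $4$.
Define
$$\Psi:\C\to\T^4=\C^2/\Z[i]^2, \hskip 30pt \Psi(z)=(z,z/s).$$
The image of $\Psi$ is dense.

We need the following facts from [{\bf S\/}, Theorem 1.6 and \S 3.1].
There is an invertible piecewise affine map $\widehat g$ of $\T^4$, with
finitely many pieces, whose linear part is constant, is unipotent, and
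fixes every vector tangent to $\Psi(\C)$. For each offset of the grids, a
translate of $\Psi$ conjugates $g$ to the restriction of $\widehat g$ to
a leaf. The same translate of $\Psi$ then conjugates
$z\mapsto g(z)+y$ to the restriction of
$$\widehat g_y(x)=\widehat g(x)+\Psi(y).$$

\begin{theorem}
\label{turning}
For almost every $y\in\C$, the map $\widehat g_y$ is ergodic on $\T^4$.
\end{theorem}

\startproof
Take $X=\T^4$ and $Y=\C$ and $S=\widehat g$ and $\kappa=0$. The map $S$
preserves measure. Every direction is tame, because the linear part of
$S$ fixes the vectors tangent to $\Psi(\C)$. Hence $T$ is full.

Let $G$ be a character of $\T^4$, and let $G^*$ be the limit of its
Birkhoff averages under $T$. The coordinate $y$ is invariant, so Lemma
\ref{full} applies to $G^*\cdot1_{\{|y|\leq R\}}$ for every $R$. Hence,
for almost every $y$, the Birkhoff averages of every character under
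$\widehat g_y$ converge almost everywhere to a constant. This implies
ergodicity.
\endproof

\subsection{What Remains Open}

We have not proved that the triangle map is strongly mixing for any
parameters. Our argument compares an eigenfunction with its own image,
and it says nothing about a correlation at a single large time. It also
says nothing about invariant measures other than Haar measure.

It would be interesting to know whether Schwartz's drifters are
themselves ergodic, with no added translation. Lemma \ref{kick} uses a
family of translations, transverse to the leaves, which commute with the
entire kick. In a drifter each of the two grids has its own such family.
Passing from one family to the other produces flux terms which need not
have the same sign.

\section{References}

\noindent
[{\bf A\/}] G. Atkinson, {\it Recurrence of co-cycles and random walks\/},
J. London Math. Soc. {\bf 13\/} (1976) 486--488.

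\medskip\noindent
[{\bf ACF\/}] F. Arana-Herrera, J. Chaika, and G. Forni, {\it Weak mixing
in rational billiards\/}, preprint, 2024.

\medskip\noindent
[{\bf AF\/}] A. Avila and G. Forni, {\it Weak mixing for interval
exchange transformations and translation flows\/}, Ann. of Math.
{\bf 165\/} (2007) 637--664.

\medskip\noindent
[{\bf CP\/}] G. Casati and T. Prosen, {\it Triangle map: a model of
quantum chaos\/}, Phys. Rev. Lett. {\bf 85\/} (2000) 4261--4264.

\medskip\noindent
[{\bf DOW\/}] M. Degli Esposti, S. O'Keefe, and B. Winn, {\it A
semi-classical study of the Casati--Prosen triangle map\/}, Nonlinearity
{\bf 18\/} (2005) 1073--1094.

\medskip\noindent
[{\bf F\/}] H. Furstenberg, {\it Strict ergodicity and transformation of
the torus\/}, Amer. J. Math. {\bf 83\/} (1961) 573--601.

\medskip\noindent
[{\bf FM\/}] G. Forni and N. Moll, {\it Cohomological equation for
geodesic flows on flat surfaces\/}, preprint, 2025.

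\medskip\noindent
[{\bf GK\/}] V. Guillemin and D. Kazhdan, {\it Some inverse spectral
results for negatively curved $2$-manifolds\/}, Topology {\bf 19\/}
(1980) 301--312.

\medskip\noindent
[{\bf GLPS\/}] F. Golse, P.-L. Lions, B. Perthame, and R. Sentis,
{\it Regularity of the moments of the solution of a transport
equation\/}, J. Funct. Anal. {\bf 76\/} (1988) 110--125.

\medskip\noindent
[{\bf HDIPB\/}] M. Horvat, M. Degli Esposti, S. Isola, T. Prosen, and
L. Bunimovich, {\it On ergodic and mixing properties of the triangle
map\/}, Physica D {\bf 238\/} (2009) 395--415.

\medskip\noindent
[{\bf JLT\/}] P.-E. Jabin, H.-Y. Lin, and E. Tadmor, {\it Commutator
method for averaging lemmas\/}, Anal. PDE {\bf 15\/} (2022).

\medskip\noindent
[{\bf KH\/}] L. Kaplan and E. J. Heller, {\it Weak quantum
ergodicity\/}, Physica D {\bf 121\/} (1998) 1--18.

\medskip\noindent
[{\bf KMS\/}] S. Kerckhoff, H. Masur, and J. Smillie, {\it Ergodicity of
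billiard flows and quadratic differentials\/}, Ann. of Math. {\bf 124\/}
(1986) 293--311.

\medskip\noindent
[{\bf M\/}] E. Mourre, {\it Absence of singular continuous spectrum for
certain self-adjoint operators\/}, Comm. Math. Phys. {\bf 78\/} (1981)
391--408.

\medskip\noindent
[{\bf NRV\/}] N. Neum\"arker, J. A. G. Roberts, and F. Vivaldi,
{\it Distribution of periodic orbits for the Casati--Prosen map on
rational lattices\/}, Physica D {\bf 241\/} (2012).

\medskip\noindent
[{\bf S\/}] R. E. Schwartz, {\it Square Turning Maps and their
Compactifications\/}, arXiv:1307.0646 (2013).

\medskip\noindent
[{\bf T\/}] R. Tiedra de Aldecoa, {\it Commutator methods for the
spectral analysis of uniquely ergodic dynamical systems\/}, Ergodic
Theory Dynam. Systems {\bf 35\/} (2015).

\end{document}
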